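# Conformal fields with zeros on compact Lorentzian manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $v$ be a conformal vector field with at least one zero on a compact smooth Lorentzian manifold of dimension $n\ge4$. We prove that either the flow of $v$ is relatively compact, or the manifold has a nonempty conformally flat open subset on which the conformal factors of the flow tend to zero along a sequence of times. For fields with zeros this gives the Lorentzian Lichnerowicz conjecture in the real-analytic case, and its version with flatness on an open set in the smooth case. It also shows that a Killing field with a zero always has a relatively compact flow. One ingredient is a Lorentzian analog of Ferrand's properness theorem: unless some open subset is conformally flat, the full conformal group acts properly on the set of timelike vectors.

## 1. Introduction

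A vector field $v$ on a Lorentzian manifold $(M,g)$ is *conformal* when
$$\mathcal L_vg=\phi\,g\tag{1.1}$$
for some function $\phi$. It is *essential* if no metric conformal to $g$ makes it a Killing field.

By the theorem of Ferrand and Obata [6, 14], the round sphere is the only compact Riemannian manifold, up to conformal equivalence, with an essential conformal group. The Lorentzian Lichnerowicz conjecture predicts that a compact Lorentzian manifold with an essential conformal group is conformally flat. Its version for a single vector field is [5, Conjecture 2]. The analogous statement fails in higher signatures [8]. For real-analytic metrics, the conjecture has been proved for simply connected manifolds [13] and, for the identity component, in dimension three [10].

Zeros of $v$ are the natural place to look for obstructions to being Killing. Their local structure is described in [3, 4, 9]. The closest global result is due to Dumitrescu, Frances, Melnick, Pecastaing and Zeghib [5]. If $(M,g)$ is compact, real-analytic and not conformally flat, they show that $v$ is Killing for some conformal metric *near each point*. As they point out, this does not decide whether $v$ is essential on $M$. Indeed, unipotent flows on Hopf manifolds are essential, although none of their zeros is locally essential.

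The theorem below gives a global conclusion, and does not assume analyticity. We say that conformal diffeomorphisms $f_j$, with $f_j^*g=e^{2a_j}g$, *collapse* an open set if $a_j\to-\infty$ at each of its points.

**Theorem 1.1.** *Let $v$ be a conformal vector field with a zero on a compact connected $C^\infty$ Lorentzian manifold of dimension $n\ge4$, and let $F^t$ be its flow. Then either*

(a) *$\{F^t\}$ is relatively compact in the conformal group, or*

(b) *some sequence $F^{t_j}$ collapses a nonempty conformally flat open set.*

In case (a), averaging over the closure of the flow yields an invariant conformal metric. Case (b) is impossible for isometries. Since a connected Lie group is compact if all its one-parameter subgroups are relatively compact, we obtain the following consequences.

**Corollary 1.2.** *Let $(M,g)$ be as in Theorem 1.1.*

(i) *Suppose that no nonempty open subset of $M$ is conformally flat, as happens when $g$ is real-analytic and not conformally flat. Then every conformal field with a zero is Killing for a conformal metric on all of $M$. The isotropy groups of the conformal group have compact identity components.*

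(ii) *With no assumption on the curvature, every Killing field with a zero has a relatively compact flow.*

In dimension three, (ii) follows from Zeghib's classification [16]. It is related to the local-freeness results for isometric actions of affine and Heisenberg groups, cf. [1].

Theorem 1.1 does not settle the whole conjecture. It says nothing about fields without zeros, and for smooth metrics it yields flatness only on an open set.

Our second main result, Theorem 3.1, concerns arbitrary sequences of conformal diffeomorphisms. A divergent sequence whose differentials stay bounded somewhere has a subsequence collapsing a conformally flat open set. Section 5 uses this to reduce Theorem 1.1 to the case of zeros at which $v$ is locally a Killing field with parabolic linear part. This reduction already contains the result of [5] for $n\ge4$.

Parabolic zeros occupy the rest of the paper. Each of them lies on a submanifold $L$ along which $v$ is null. Sections 6 and 7 describe the structures induced on $L$ and the return maps of the flow. We then show that $L$ is compact (Section 8), that its only recurrent points are zeros of $v$ (Section 9), and that it attracts a conformally flat open set (Section 10).

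## 2. Preliminaries

Throughout, $(M,g)$ is as in Theorem 1.1. Norms $\|\cdot\|$, lengths and distances refer to a fixed auxiliary Riemannian metric, unless stated otherwise. The letters $C,c$ denote positive constants that may vary. The zero vector counts as null.

Let $f^*g=e^{2a}g$, let $\Upsilon=da$, and let $\mathsf P$ be the Schouten tensor. Then
$$\begin{aligned}(\nabla df)(w,w')&=df\big(\Upsilon(w)w'+\Upsilon(w')w-g(w,w')\Upsilon^\sharp\big),\\ \nabla\Upsilon&=\Upsilon\otimes\Upsilon-\tfrac12g(\Upsilon,\Upsilon)\,g+\mathsf P-f^*\mathsf P.\end{aligned}\tag{2.1}$$
We call $(f,df,\Upsilon)$ the *data* of $f$. Along any curve, (2.1) is a system of ordinary differential equations for the data, and it makes sense even for noninvertible $df$. Thus, a bound on the data at a point gives a bound on a ball whose radius depends only on the first bound.

We use the normal Cartan connection [2]. Write $\mathbb R^{2,n}=\mathbb Re_0\oplus\mathbb R^{1,n-1}\oplus\mathbb Re_\infty$, with $e_0,e_\infty$ null. Let $P\subset G=\mathrm{PO}(2,n)$ be the stabilizer of $o=[e_0]$. The Lie algebra is $\mathfrak g=\mathfrak g_{-1}\oplus\mathfrak g_0\oplus\mathfrak g_1$, with $\mathfrak g_{-1}=\mathbb R^{1,n-1}$, and we set $(x\wedge y)z=\langle x,z\rangle y-\langle y,z\rangle x$. In the chart $x\mapsto\exp(x)o$, an element $h\in P$ acts by
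$$h(x)=\frac{\Lambda(x+\langle x,x\rangle y)}{\sigma(x)},\qquad\sigma(x)=1+2\langle y,x\rangle+\langle y,y\rangle\langle x,x\rangle,\tag{2.2}$$
where $\Lambda$ is a linear conformal map and $y\in\mathbb R^{1,n-1}$.

Let $\pi:\mathcal B\to M$ be the Cartan bundle, $\varpi$ the connection and $\kappa$ its curvature function. A point of $\mathcal B$ amounts to the 1-jet of a conformal metric at a point of $M$, together with an orthonormal frame. We write $\exp_b\eta$ for the time-one flow of $\varpi^{-1}(\eta)$ applied to $b$.

The conformal group acts properly on $\mathcal B$, cf. [11, Theorem I.3.2]. Hence a sequence whose data and functions $a_j$ are bounded at some points $x_j$ has a convergent subsequence.

If $f(b)=b'h$, with $b,b'$ in a fixed compact set, then the 2-jet of $f$ at $\pi(b)$ is that of $h$ at $o$, read in bounded frames. The next lemma is a standard way of moving this information along paths, cf. [7, 9].

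**Lemma 2.1.** *For every compact $\mathcal B_0\subset\mathcal B$ there is $\varepsilon>0$ with the following property. Let $f(b)=b'h$, with $b,b'\in\mathcal B_0$. Let $k:[0,1]\to G$ be a path starting at $1$, such that both $k(s)$ and $hk(s)o$ have length at most $\varepsilon$. Let $\beta$ be the path from $b$ with $\varpi(\dot\beta)=k^{-1}\dot k$. Then*
$$f(\beta(1))=b''\exp(-x)\,h\,k(1),$$
*where $x$ is the coordinate of $hk(1)o$ and $b''$ lies in a compact set depending only on $\mathcal B_0$.*

*Proof.* Write $hk(s)=\exp(x(s))p(s)$, with $p(s)\in P$. The path $f(\beta(s))p(s)^{-1}$ starts at $b'$, and $\varpi$ takes the value $\dot x$ on its velocity. It is therefore short. ∎

**Remark 2.2.** Let $\bar v$ be a conformal field on a Riemannian manifold of dimension at least two, and let $z$ be a nonisolated zero of $\bar v$. Then the zero set is a submanifold near $z$, along which $\nabla\bar v$ is skew-adjoint and has a constant characteristic polynomial. In dimension two, $\bar v$ is holomorphic and vanishes near $z$. In higher dimensions, essential zeros are isolated, so that $\bar v$ is Killing for a conformal metric near $z$. See [4, Sections 3–4].

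**Remark 2.3.** Consider conformal linear maps from a fixed tangent space of $M$ to other tangent spaces. Suppose that such a map multiplies $g$ by $\lambda^2$, and multiplies the norm of a fixed null vector $w\ne0$ by $\mu\lambda$. It then sends a fixed nonzero tensor of type $(1,k+3)$ to a tensor of norm at least
$$c\,\lambda^{-k-2}\max(\mu,1/\mu)^{-k-4}.$$
In fact, the map is triangular relative to the flags $\mathbb Rw\subset w^\perp$. Its diagonal blocks scale norms by $\mu\lambda,\ \lambda,\ \lambda/\mu$, up to bounded factors. The leading nonzero graded component of the tensor is affected only by these blocks.

## 3. Sequences with bounded differentials

Degeneration of conformal maps to submersions onto null geodesics was studied by Frances [7]. Locally, it occurs in nonflat plane waves. The point of the next theorem is that compactness excludes them.

**Theorem 3.1.** *Let $f_j$ be conformal diffeomorphisms of $(M,g)$ with no convergent subsequence. If $\|df_j\|$ is bounded at some points $x_j$, then a subsequence of $f_j$ collapses a nonempty conformally flat open set.*

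*Proof.* We pass to subsequences freely.

*Step 1: we may assume that the data at $x_j$ are bounded.* Write $f_j(b_j)=b_j'h_j$, with $b_j,b'_j$ bounded and $b_j$ over $x_j$. In (2.2), the maps $\Lambda_j$ are bounded. Suppose that $\|y_j\|\to\infty$. We may assume that $y_j/\|y_j\|\to y$ and that $\langle y_j,y_j\rangle$ has a constant sign. Choose a nonnull $x$ with $\langle y,x\rangle>0$ and $\langle x,x\rangle\langle y_j,y_j\rangle\ge0$. At $sx$, for $0<s\le1$, we have
$$\sigma_j\ge c\big(1+s\|y_j\|+s^2|\langle y_j,y_j\rangle|\big),\qquad\|d\sigma_j\|\le C\sigma_j/s .$$
So $dh_j$ is uniformly bounded on this segment, and Lemma 2.1 applies to a short initial piece of it. At the end of that piece, $dh_j$ and $d\log\sigma_j$ are bounded. This gives new points $x_j$ with bounded data.

*Step 2: the limit map.* We now have $a_j(x_j)\to-\infty$, and we may assume that $x_j$ and the data at $x_j$ converge. Consider the open set of points near which the data are uniformly bounded, and let $U$ be its component containing $\lim x_j$.

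By (2.1), the data converge on $U$, locally uniformly, to a solution $(f,df,\Upsilon)$ of (2.1). Also, $a_j\to-\infty$ on $U$. Moreover,
$$\text{if the limit data are bounded at points }p_i\in U\text{ and }p_i\to p,\text{ then }p\in U.\tag{3.1}$$
The rank of $df$ is constant, since $df$ satisfies a linear equation. As $e^{2a_j}\to0$, we have $df=\vartheta\otimes w$, with both $\vartheta$ and $w$ null. It remains to show that the Weyl tensor $W$ vanishes on $U$.

For a null vector $u$, let $Q(u)$ be the Hilbert–Schmidt norm of the endomorphism $W(\cdot,u)u$ of $u^\perp/\mathbb Ru$. The function $Q$ is continuous, homogeneous of degree two and conformally invariant. It vanishes on the null cone at a point only if $W$ vanishes there, because the space of Weyl tensors is irreducible under $\mathrm O(1,n-1)$. Passing to the limit gives
$$Q(u)=Q(df\,u)=\vartheta(u)^2Q(w).\tag{3.2}$$

Suppose that $W_x\neq0$ for some $x\in U$. Then $df$ has rank one. Let $\alpha$ be a null geodesic with $\alpha(0)=f(x)$, tangent to the image of $df_x$. By (3.2), $Q(\dot\alpha)\ge c$ on some interval $[-\delta,\delta]$. Since $M$ is compact, (3.2) also shows that
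$$\|df\|\le C\ \text{ wherever }f=\alpha(r),\ |r|\le\delta,\text{ and }df\text{ has image }\mathbb R\dot\alpha(r).\tag{3.3}$$
Let $K$ be the component through $x$ of the fiber of $f$. It is a null hypersurface, closed in $U$. By (2.1), the image of $df$ is constant along $K$, so (3.3) holds on $K$.

*Step 3: $\Upsilon$ is bounded on $K$.* Suppose that $\|\Upsilon\|=m$ is very large at $p\in K$. Choose a null geodesic $\Gamma$ from $p$ with $\|\dot\Gamma(0)\|=1$, $\Upsilon(\dot\Gamma(0))\ge cm$ and $df\,\dot\Gamma(0)\ne0$. Put $\psi=\Upsilon(\dot\Gamma)$. As long as $\Gamma$ stays in $U$ and $|r|<\delta$, equations (2.1) and (3.3) give
$$f\circ\Gamma=\alpha\circ r,\qquad\ddot r=2\psi\dot r,\qquad0<|\dot r|\le C,\qquad\dot\psi=\psi^2+O(1).$$
By the last equation, this can last only up to a time $s_0\le C/m$. Then $|r|\le\delta/2$ on $[0,s_0)$, so that $\Gamma(s_0)\notin U$. By (3.1), $\Upsilon$ is unbounded as $s\to s_0$.

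Take a parallel null frame $\dot\Gamma,\nu,e_i$, with $g(\dot\Gamma,\nu)=1$. Then (2.1) reads
$$\tfrac{d}{ds}\Upsilon(e_i)=\psi\,\Upsilon(e_i)+O(1),\qquad\tfrac d{ds}\Upsilon(\nu)=-\tfrac12\textstyle\sum_i\Upsilon(e_i)^2+O(1).$$
Hence $\psi$ itself is unbounded, and so $\psi\ge1/(2(s_0-s))$ near $s_0$. Therefore $\dot r=\dot r(0)\exp(2\int\psi)$ is unbounded, which is a contradiction.

*Step 4.* By Step 3 and (3.1), $K$ is compact. So $f_j\to f(x)$ uniformly on $K$. For large $j$, the compact null hypersurface $f_j(K)$ lies in the domain of a function with timelike gradient. At a maximum of that function on $f_j(K)$, the tangent space is spacelike. This contradiction proves that $W=0$ on $U$. ∎

**Remark 3.2.** If $df_j\,w_j$ is bounded for timelike vectors $w_j$ in a compact set, then $df_j$ is bounded at their base points. Indeed, for small $w'$, the images of $w_j+w'$ and $w_j-w'$ lie in the same convex timelike cone and have a bounded sum. Thus, if no nonempty open set is conformally flat, the conformal group acts properly on timelike vectors.

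## 4. Umbilical null hypersurfaces

From now on $v$ is a conformal field with flow $F^t$. We set
$$\xi=g(v,\cdot),\qquad q=g(v,v),\qquad Z=\{v=0\},\qquad N=\{q=0\}.$$
Fix null vectors $\ell,\nu\in\mathbb R^{1,n-1}$ with $\langle\ell,\nu\rangle=1$. The next lemma is a conformal version of Zeghib's construction of approximately stable hypersurfaces [17].

**Lemma 4.1.** *Suppose that $b_j\to b$ in $\mathcal B$ and*
$$F^{t_j}(b_j)=b_j'\exp(T_j\,\ell\wedge w_j),\qquad w_j=e_j+c_je_0 .$$
*Here the $b_j'$ are bounded, the $e_j\in\mathbb R^{1,n-1}$ are unit vectors orthogonal to $\ell$ and $\nu$, and $(1+|c_j|)^k/T_j\to0$ for every $k$. Then $\pi(b)$ lies on a totally umbilical null hypersurface $H$ to which $v$ is tangent. It contains $\pi(\exp_bx)$ for all small $x\in\ell^\perp$.*

*Proof.* Let $\mathfrak q\subset\mathfrak g$ be the stabilizer of $\mathbb R\ell$, and let $h_j=\exp(T_j\,\ell\wedge w_j)$. Multiplying matrices in the span of $\ell,w_j,\nu$, one finds that
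$$h_j=k_jm_jk_j,\qquad k_j=\exp(-2T_j^{-1}\nu\wedge w_j).$$
Here $m_j$ sends $\ell$ to $-2T_j^{-2}\nu$ and $\nu$ to $-\frac12T_j^2\ell$. On $\{\ell,\nu\}^\perp$ it is the reflection $r_j$ in $w_j^\perp$. The elements $k_j$ fix $e_0$, and tend to $1$ faster than any power of $1/(1+|c_j|)$.

For small $\eta\in\mathfrak q$, consider the paths $k_j^{-1}\exp(s\eta)k_j$. The vector $\exp(s\eta)e_0$ is orthogonal to $\ell$. Modulo $\ell$, it traces a curve $y(s)$ in the conformal sphere $S^{n-2}$ of $\{\ell,\nu\}^\perp$. The image path $k_jm_j\exp(s\eta)o$ has the length of $r_jy(s)$, up to $o(1)$. There are two cases.

* If $c_j$ is bounded, this length is small for all small $\eta$.
* If $|c_j|\to\infty$, we may assume that $e_j\to e$. Then $r_j$ is the inversion in a sphere through $o$, with normal $e_j$ and radius $\rho_j\to0$. If $\dot y(0)\notin\mathbb Re$, the distance from $y(s)$ to the center is at least $c(s+\rho_j)$. So the length is $O(\rho_j)$.

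Lemma 2.1 therefore applies for a dense set of $\eta$ in a ball of $\mathfrak q$. It gives points $\beta_j\to\exp_b\eta$ with
$$F^{t_j}(\beta_j)=b_j''p_j,\qquad p_j=\exp(-x_j)\,k_j\,m_j\exp(\eta)\,k_j,$$
where $b_j''$ and $x_j$ are bounded.

Let $\mathsf K=\varpi(\tilde v)$, where $\tilde v$ is the lift of $v$ to $\mathcal B$. By equivariance, $\mathrm{Ad}(p_j)\mathsf K(\beta_j)=\mathsf K(b_j'')$ is bounded. Now $\mathrm{Ad}(m_j)$ is bounded on $\mathfrak q$ by a power of $1+|c_j|$. It expands the complement $\nu\wedge\{\ell,\nu\}^\perp$ of $\mathfrak q$ by $T_j^2$, up to such a power. Hence $\mathsf K(\exp_b\eta)\in\mathfrak q$.

Similarly, let $\eta_1,\eta_2\in\mathfrak q$ and $\eta_{i,j}=\mathrm{Ad}(k_j^{-1})\eta_i$. Then
$$\mathrm{Ad}(p_j)\,\kappa_{\beta_j}(\eta_{1,j},\eta_{2,j})=\kappa_{b_j''}\big(\mathrm{Ad}(p_j)\eta_{1,j},\mathrm{Ad}(p_j)\eta_{2,j}\big)$$
is bounded by a power of $1+|c_j|$. So $\kappa(\mathfrak q,\mathfrak q)\subset\mathfrak q$ at $\exp_b\eta$. By continuity, both conclusions hold for all small $\eta\in\mathfrak q$.

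Vary the ray $\exp_b(s\eta)$ in a direction $\eta'\in\mathfrak q$. The value $J$ of $\varpi$ on the variation field satisfies
$$\dot J=\eta'-[\eta,J]+\kappa(\eta,J),\qquad J(0)=0,$$
and so it stays in $\mathfrak q$. Thus $\exp_b$ maps a ball of $\mathfrak q$ onto an integral manifold of $\varpi^{-1}(\mathfrak q)$, to which $\tilde v$ is tangent.

Since $\mathfrak q$ is graded and $\mathfrak q\cap\mathfrak g_{-1}=\ell^\perp$, the projection $H$ of this manifold is a null hypersurface. Along a section over $H$, the $\mathfrak g_0$-part of $\varpi$ is the restriction of a Weyl connection, and it preserves the null line of $H$. Hence $H$ is totally umbilical. ∎

Suppose that $q\ge0$, so that $dq=0$ on $N$. We call $z\in N$ *regular* if the following holds near $z$:

* $N$ is a submanifold of dimension at least two, with $TN=\ker\mathrm{Hess}\,q$;
* $N$ lies in a totally umbilical null hypersurface $H$ to which $v$ is tangent.

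Regular points form a flow-invariant open subset of $N$.

The local quotient of $H$ by its null geodesics is a Riemannian conformal manifold of dimension $n-2$. The field $v$ projects to a conformal field $\bar v$ on it, and $N$ is the preimage of the zero set of $\bar v$. On $H$ we have $q=g(\bar v,\bar v)$ and $\xi=g(\bar v,\cdot)$. By Remark 2.2, at regular points,
$$\mathrm{Hess}\,q=2g(A\cdot,A\cdot)\quad\text{and}\quad d\xi=2g(A\cdot,\cdot)\quad\text{on }TH.\tag{4.1}$$
Here $A=\nabla\bar v$ is skew-adjoint and vanishes exactly on $TN$. Its eigenvalues are locally constant along $N$. Note that $TH=v^\perp$ at points of $N\smallsetminus Z$.

## 5. The zeros of $v$

Assume that the flow is not relatively compact, so that $F^t$ leaves every compact set as $|t|\to\infty$. By Theorem 3.1, conclusion (b) of Theorem 1.1 holds unless
$$\min_{x\in M}\|dF^t_x\|\to\infty\quad\text{as }|t|\to\infty.\tag{5.1}$$
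**We assume (5.1) for the rest of the paper.** Since $dF^tv=v$, Remark 3.2 gives $q\ge0$.

**Proposition 5.1.** *Every zero $p$ of $v$ is a regular point of $N$. Near $p$, the field $v$ is Killing for a conformal metric, and $v=Bx$ in suitable coordinates, with*
$$B=\ell\wedge e+A.\tag{5.2}$$
*Here $e$ is a unit vector orthogonal to $\ell$ and $\nu$, while $A$ is skew-adjoint and annihilates $\ell,e,\nu$. In these coordinates, $N$ is the subspace $\ell^\perp\cap\ker A$.*

*Proof.* Let $B=\nabla v_p$. As $q\ge0$, the image of $B$ contains no timelike vectors.

If $\phi(p)\ne0$, then $B$ is singular only when its skew-adjoint part has the eigenvalue $-\phi(p)/2$. In that case $B$ is semisimple, and its eigenvalues have real parts $0,\ \phi(p)/2,\ \phi(p)$. So $e^{tB}$ is bounded in one time direction, contrary to (5.1). Thus $B\in\mathfrak{so}(1,n-1)$. It is not elliptic, by (5.1). It is not hyperbolic, since its image would then contain a timelike vector. This proves (5.2).

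The 2-jet of $v$ at $p$, read in a frame $b\in\mathcal B$, is $Bx+\langle x,x\rangle y-2\langle y,x\rangle x$ for some $y$. In normal coordinates of a metric corresponding to $b$,
$$q=\langle Bx,Bx\rangle+2\langle x,x\rangle\langle Bx,y\rangle+O(\|x\|^4).$$
At $x=se$ this equals $-2s^3\langle\ell,y\rangle+O(s^4)$, so $y\perp\ell$. Changing $b$ alters $y$ by an arbitrary element of the image of $B$. We may therefore assume that $By=0$ and $y\perp\ell,\nu$.

Now $F^t(b)=bh_t$, where $h_t$ is given by (2.2) with $e^{tB}$ and $ty$ in place of $\Lambda$ and $y$. Suppose that $y\ne0$. For $t>0$, the path $h_t(sy)=sy/(1+st\langle y,y\rangle)$, $0\le s\le s_0$, is no longer than the path $sy$. At $s_0y$, the denominator in (2.2) is at least $ct^2$, and the numerator is $O(t)$. Their differentials are $O(t^2)$. So $dh_t$ is bounded at $s_0y$, and Lemma 2.1 contradicts (5.1). Hence $y=0$.

It follows that
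$$F^t(\exp_bx)=\exp_b(e^{tB}x)\,e^{tB}$$
whenever both $x$ and $e^{tB}x$ are small, however large $t$ is. In the coordinates $x\mapsto\pi(\exp_bx)$ we thus have $v=Bx$. At all such points, $F^t$ preserves the metric that makes the frames $\exp_bx$ orthonormal.

For small $x\in\ell^\perp$, put $x_t=x-2t^{-1}\langle x,e\rangle\nu$. Then $x_t\to x$, and $e^{tB}x_t$ stays small. The vectors $-2t^{-2}e^{-tB}\nu$ at $x_t$ tend to $\ell$, while their images tend to $0$. So the coordinate vector $\ell$ is null at $x$.

On $\ell^\perp\cap\ker A$ we have $v=-\langle x,e\rangle\ell$, and so this subspace lies in $N$. It is also the kernel of $\mathrm{Hess}\,q$ at $p$, since $\langle Bx,Bx\rangle=\langle x,\ell\rangle^2+\langle Ax,Ax\rangle$. Hence it coincides with $N$ near $p$. Finally, Lemma 4.1 applies to $F^t(b)=be^{tA}\exp(t\,\ell\wedge e)$, and provides $H$. ∎

Let $L$ be a connected component of the set of regular points that contains a zero of $v$, and let $d=\dim L$. It is a flow-invariant embedded submanifold, open in $N$. The set $Z\cap L$ is a compact hypersurface of $L$. The symbol $L_+$ will denote any connected component of $L\smallsetminus Z$.

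## 6. Induced structures on $L\smallsetminus Z$

Along $L\smallsetminus Z$, let $\mathcal T$ be the orthogonal complement of $v^\perp$ relative to $\mathrm{Hess}\,q$. It has rank $d+1$, and $\mathcal T\cap v^\perp=TL$. Let $\mathcal E$ be the $g$-orthogonal complement of $\mathcal T$, so that $v^\perp=TL\oplus\mathcal E$.

From now on, $\nu$ denotes a null vector in $\mathcal T$ with $g(v,\nu)=1$. Using (4.1), we define a function $\varrho>0$ and a 1-form $\omega_g$ on $L\smallsetminus Z$ by
$$\mathrm{Hess}\,q(\nu,\nu)=2\varrho^{-2},\qquad d\xi(w,\cdot)=2\omega_g(w)\,\xi\quad\text{for }w\in TL.$$
Replacing $g$ by $e^{2a}g$ turns $\varrho$ into $e^a\varrho$ and $\omega_g$ into $\omega_g+da$. Therefore
$$\gamma=\varrho^{-2}g|_{TL},\qquad\omega=\omega_g-d\log\varrho\tag{6.1}$$
depend only on $v$ and the conformal structure. So the flow preserves them. Both annihilate $v$, and $\gamma$ is positive definite on $TL/\mathbb Rv$. We write $|\cdot|$ for $\gamma$-norms.

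Among the vectors $w$ with $g(v,w)=1$, the vector $\nu$ minimizes $\mathrm{Hess}\,q$. Hence
$$\varrho\ge c\|v\|.\tag{6.2}$$

The null direction of $g|_{TL}$ is a smooth line field on all of $L$. A path in $L$ is *horizontal* if it is orthogonal to this line field for the auxiliary metric.

Near a point of $Z$, Proposition 5.1 gives $v=-x\ell$ on $L$, where $x$ is a defining function of $Z\cap L$ and $\ell$ is a smooth nonzero field. So $\varrho$ is $|x|$ times a smooth positive function, and $\omega_g=dx/x+O(1)$. Consequently, near $Z\cap L$,
$$|\omega|\le C\varrho,\qquad\text{and}\qquad\Big|\frac{d}{ds}\log\varrho(y(s))\Big|\le C|\dot y|\ \text{ for horizontal paths }y(s).\tag{6.3}$$

By a *flow box* at $z\in L\smallsetminus Z$ we mean the map $S\times\mathbb R\to M$ given by $(y,s)\mapsto F^s(y)$, for a small hypersurface $S\ni z$ transverse to $v$. We equip $S\times\mathbb R$ with a metric in the pulled-back conformal class such that
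$$v=\partial_s\text{ is Killing},\qquad\varrho=1\text{ and }d\xi(\mathcal E,\nu)=0\text{ along }L.\tag{6.4}$$
Such a metric exists. The last two conditions prescribe the conformal factor along $L$ and its derivative in the directions of $\mathcal E$, in a flow-invariant way. The submanifold $\Sigma=S\cap L$ carries the Riemannian metric $\gamma$, whose Levi-Civita connection we denote by $D$.

**Remark 6.1.** Let $z\notin Z$ be a point of the closure of $L$. The eigenvalues in (4.1) are constant on $L$, so $\mathrm{Hess}\,q$ restricted to $v^\perp$ still has rank $n-d-1$ at $z$. This has two consequences.

(i) Near $z$, the set $N$ lies in a submanifold of dimension $d+1$ on which $\xi$ has no zeros. One obtains it by equating to zero $n-d-1$ suitable derivatives of $q$ in directions belonging to $v^\perp$ at $z$.

(ii) The objects $\mathcal T,\mathcal E,\varrho^{-2}$ have smooth extensions to a neighborhood of $z$. Suppose in addition that $\varrho$ is bounded on a sequence in $L$ tending to $z$. Then $\mathrm{Hess}\,q$ has rank $n-d$ at $z$, and $N$ lies locally in a submanifold of dimension $d$. Prescribing the conformal factor along that submanifold, we get a smooth flow box at $z$ satisfying (6.4).

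## 7. Return maps

Given two flow boxes, a *return map* is a germ $\bar R:S\to S'$ at a point of $\Sigma$, of the form $\bar R(y)=F^{\tau(y)}(y)$. Then $R(y,s)=(\bar R(y),s-\tau(y))$ is a conformal map between the boxes. We write $g$ for the metrics (6.4) of both boxes, so that $R^*g=e^{2a}g$.

By (6.4), along $L$ we have $a=0$ and $da=\zeta\xi$ for some function $\zeta$. In particular, $\bar R$ is a $\gamma$-isometry from $\Sigma$ to $\Sigma'$.

Let $u=d\tau$ on $\Sigma$, identified with its $\gamma$-dual vector. In each box, choose $\nu$ orthogonal to $\Sigma$. Then $dR$ preserves $\mathcal E$ and, with $T\Sigma$ and $T\Sigma'$ identified by $\bar R$,
$$dR\,v=v,\qquad dR\,w=w-u(w)v\quad(w\in T\Sigma),\qquad dR\,\nu=\nu+u-\tfrac12|u|^2v.\tag{7.1}$$

Equation (a) below is an approximate conformal counterpart of the master equation for multiple Killing horizons [12].

**Lemma 7.1.** *With error terms bounded by constants that depend only on the two boxes,*

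(a) $Du=\zeta\gamma-u\otimes\omega-\omega\otimes u+O(1)$,

(b) $d\zeta+\zeta\omega=(1-|\omega|^2)u+\omega(u)\omega+D_u\omega+d\omega(u,\cdot)+O(1)$,

(c) $\omega(u)=O(1)$.

*Proof.* Since $v$ is Killing, $\nabla_wv=\omega(w)v$ for $w\in TL$. So, for $s$-independent fields $w_1,w_2$ tangent to $\Sigma$,
$$\nabla_{w_1}w_2=D_{w_1}w_2+\mathsf b(w_1,w_2)v\quad\text{modulo }\mathcal E,$$
with a bounded tensor $\mathsf b$. Evaluate the first equation of (2.1) for $R$ on $w_1,w_2$, and take the inner product with $\nu$. By (7.1), the result is
$$\mathsf b'-\mathsf b-Du-u\otimes\omega-\omega\otimes u=-\zeta\gamma.$$
This is (a).

For (b), write $\mathsf R(w_1,w_2,w_3,w_4)=g(\mathsf R(w_1,w_2)w_3,w_4)$ for the curvature tensor. For $w\in T\Sigma$ we have $\nabla_wda=(d\zeta+\zeta\omega)(w)\,\xi$. The conformal transformation law of curvature then gives
$$\mathsf R(dR\,w,dR\,\nu,dR\,\nu,v)=\mathsf R(w,\nu,\nu,v)+(d\zeta+\zeta\omega)(w).\tag{7.2}$$
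For $w,w'\in TL$ one has
$$\begin{gathered}\mathsf R(w,w')v=d\omega(w,w')\,v,\qquad d\omega(v,\cdot)=0,\qquad\mathsf R(v,\nu,\nu,v)=|\omega|^2-1,\\ \mathsf R(w,\nu,u,v)=(D_u\omega)(w)+\omega(u)\omega(w)\quad\text{if }w\in T\Sigma.\end{gathered}$$
The first two relations follow from $\nabla_wv=\omega(w)v$ and the invariance of $\omega$. The other two follow from the Killing identity $\nabla^2_{w,w'}v=\mathsf R(w,v)w'$, together with $\mathrm{Hess}\,q(\nu,\nu)=2$ and $d\xi(\mathcal E,\nu)=0$. Substituting (7.1) into (7.2) and using these relations gives (b).

For (c), take the null geodesic with initial velocity $\nu$ and affine parameter $r$. Its image under $R$ has the affine parameter $r+\zeta r^2+O(r^3)$. Comparing cubic terms in $q\circ R=e^{2a}q$, we see that the terms with $\zeta$ cancel. This leaves
$$\nabla^3q(dR\,\nu,dR\,\nu,dR\,\nu)=\nabla^3q(\nu,\nu,\nu).$$
Along $L$, the tensor $\nabla^3q$ is symmetric, since $dq=0$ there. Also, $\mathrm{Hess}\,q(w',\cdot)=2\xi(w')\xi$ for $w'\in\mathcal T$. Differentiating this along $w\in TL$ gives $\nabla^3q(w,\cdot,\cdot)=4\omega(w)\,\xi\otimes\xi$ on $\mathcal T$. By (7.1), the left-hand side above is therefore $12\,\omega(u)+O(1)$. ∎

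**Remark 7.2.** By (a) and (b), the triple $(\tau,u,\zeta)$ satisfies a system of ordinary differential equations of linear growth along paths in $\Sigma$. It thus stays bounded on any path of finite length, as long as $\bar R$ takes values in the second box. Hence return maps can be continued along such paths. We use this in two ways.

(i) A return map sending a point near the center of $\Sigma$ to another such point extends to a ball of fixed radius.

(ii) Given a path $y(s)$ in $L_+$ and a number $T(0)$, there is a unique horizontal *companion path* $F^{T(s)}(y(s))$. It has the same $\gamma$-speed as $y$. The function $T$ stays bounded as long as both paths have finite length and converge to points admitting flow boxes.

Call $L_+$ *recurrent* if it contains a point $z$ with $F^{t_j}(z)\to z$ for some $t_j\to\infty$.

**Lemma 7.3.** *Let $L_+$ be recurrent. Near each of its points there are return maps from a flow box to itself, defined on a fixed ball of $\Sigma$, such that $\bar R_j\to\mathrm{Id}$, while $\tau_j\to\infty$ and $|u_j|\to\infty$ uniformly. They continue along paths in $L_+$. At each point, $\zeta_j/|u_j|$ is bounded.*

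*Proof.* At a recurrent point $z$, Remark 7.2(i) gives return maps on a fixed ball. A subsequence converges to a $\gamma$-isometry fixing $z$. Replacing them by suitable powers, we get $\bar R_j\to\mathrm{Id}$ and $\tau_j(z)\to\infty$.

Suppose that $u_j$ is bounded at some points of the ball, along a subsequence. Then so is $\tau_j$, by (7.1) and (5.1). If $\tau_j$ is bounded at some points, then so are $u_j$ and $\zeta_j$. In either case, Remark 7.2 would bound $\tau_j(z)$. So the divergence is uniform.

An isometry is determined by its 1-jet, and the radius in Remark 7.2(i) is locally uniform. Hence the set of points admitting such sequences is open and closed in $L_+$.

Finally, divide $(u_j,\zeta_j)$ by $\max(|u_j|,|\zeta_j|)$, evaluated at a given point. By Lemma 7.1, a subsequence converges in $C^1$ to a nonzero solution $(u,\zeta)$ of (a)–(c) without error terms. At a zero of $u$ we would have $Du=\zeta\gamma\ne0$. Then $u_j$ would have zeros nearby for large $j$, which is impossible. So $u$ has no zeros, and the last claim follows. ∎

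**Lemma 7.4.** *Let $L_+$ be nonrecurrent. Then some orbit in $L_+$ accumulates on $Z$. Any path of finite $\gamma$-length starting on this orbit has companion paths lying arbitrarily close to $Z$, each within a compact subset of $L_+$.*

*Proof.* Take a closed collar of $Z\cap\overline{L_+}$ in $L_+$. Orbits starting close to $Z$ remain in the collar for a long time. Either one of them never leaves it, or a limit of exit points has its whole backward orbit in the collar. So some half-orbit lies in the collar. It accumulates on $Z$, since otherwise its closure would contain a minimal set within $L_+$. The second claim follows from (6.3) and Remark 7.2(ii). ∎

**Proposition 7.5.** *One has $\omega=0$ on $L\smallsetminus Z$.*

*Proof.* If $L_+$ is nonrecurrent, all its orbits accumulate on $Z$, by Lemma 7.4. The invariant function $|\omega|$ then vanishes, by (6.3).

If $L_+$ is recurrent, take the limit $(u,\zeta)$ from the proof of Lemma 7.3. Then $u$ is a closed 1-form without zeros, and $\omega(u)=0$. Differentiating the last equality and using (a), we get
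$$D_u\omega=-\zeta\omega+|\omega|^2u+d\omega(u,\cdot).$$
So (b) becomes
$$d\zeta+2\zeta\omega=u+2\,d\omega(u,\cdot).\tag{7.3}$$
Contracting (a) with $u$ gives $\omega=-d\log|u|+\zeta|u|^{-2}u$. Hence
$$d\omega=|u|^{-2}(d\zeta+2\zeta\omega)\wedge u .$$
Modulo $u$, the right-hand side of (7.3) is therefore $-2$ times its left-hand side. So $d\zeta+2\zeta\omega$ is a multiple of $u$, and $d\omega=0$.

Now (7.3) reads $d\zeta+2\zeta\omega=u$. Its exterior derivative is $d\zeta\wedge\omega=0$, whence $u\wedge\omega=0$. Together with $\omega(u)=0$, this gives $\omega=0$. ∎

## 8. Compactness of $L$

**Lemma 8.1.** *The submanifold $L$ is complete for the auxiliary metric.*

*Proof.* Let a path of finite length in $L$ converge to $z\in N$. It suffices to show that $z$ is regular. By Proposition 5.1, we may assume that $z\notin Z$ and that the path lies in some $L_+$.

By Proposition 7.5, $d\log\varrho=\omega_g$, which is bounded along the path. So $\varrho$ is bounded there, and Remark 6.1(ii) provides a flow box at $z$. By (6.2), the path has finite $\gamma$-length.

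Suppose that $L_+$ is nonrecurrent. Extend the path so that it starts on the orbit of Lemma 7.4. It then has a companion path converging in $L_+$. By Remark 7.2(ii), $z$ lies on the orbit of the limit, and so it is regular.

Suppose that $L_+$ is recurrent. Choose points $z_i\to z$ of $L_+$ in the flow box at $z$. The box metric, with frames whose null vectors are $v$ and $\nu$, gives a bounded sequence $b_i$ over $z_i$. By (7.1) and $da=\zeta\xi$, each return map of Lemma 7.3 at $z_i$ satisfies
$$F^{\tau}(b_i)=b'\exp\big(\ell\wedge(u+c_0\zeta e_0)\big).$$
Here $b'$ is bounded independently of $i$, and $c_0$ is a universal constant. For each $i$ we can make $|u|$ arbitrarily large while $\zeta/|u|$ stays bounded. So Lemma 4.1 applies to a diagonal sequence. It gives a totally umbilical null hypersurface $H\ni z$ to which $v$ is tangent.

Let $\rho$ be a defining function of $H$. At a point $y\in N$ near $z$, both $q$ and $dq$ vanish. So $q=O(\rho(y)^2)$ at the nearest point of $H$. There, $v$ is within $O(|\rho(y)|)$ of the null direction of $H$. Hence $d\rho$ is within $O(|\rho|)$ of a multiple of $\xi$ on $N$.

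Since $\xi$ annihilates $TL$, paths in $L$ satisfy $|\dot\rho|\le C|\rho|\,\|\dot y\|$. By Gronwall's inequality, $H$ contains the end of our path, and a neighborhood in $L$ of each of its points.

Thus $\bar v$ has a nonisolated zero at $z$. By Remark 2.2, $N\cap H$ is a submanifold near $z$, of dimension at least $d$. But $\mathrm{Hess}\,q$ has rank $n-d$ at $z$. So this submanifold has dimension $d$ and equals $N$ near $z$. Hence $z$ is regular. ∎

The next proof is a summability argument of the kind used by Denjoy, Schwartz and Sacksteder, cf. [15].

**Proposition 8.2.** *The submanifold $L$ is compact.*

*Proof.* Otherwise, $L$ contains a minimizing ray. By Proposition 5.1, the part of $L$ near $Z$ is relatively compact in $L$. So we may assume that the ray stays at a positive distance from $Z$.

Cover the closure of the ray in $M$ by finitely many neighborhoods as in Remark 6.1(i). On each of the corresponding $(d+1)$-dimensional submanifolds, choose coordinates $(r,y)$ with
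$$\xi=k\Big(dr-\sum_ih_i\,dy^i\Big),\qquad k>0.$$
The submanifold $L$ is an integral manifold of $\xi$. By Lemma 8.1, its pieces through a smaller neighborhood are disjoint graphs $r=r(y)$ over a fixed ball. We call them plaques.

The separation $\delta=k\,|r'-r|$ of two plaques satisfies
$$d\log\delta=d\log k+\sum_i\partial_rh_i\,dy^i+O(\delta)=2\omega_g+O(\delta).$$
By Proposition 7.5, this means that
$$d\log(\delta/\varrho^2)=O(\delta).\tag{8.1}$$
A change of chart multiplies a small $\delta$ by $1+O(\delta)$.

Take points $z_i$ on the ray at a small fixed spacing, and for each $i$ a chart containing $z_i$ and $z_{i+1}$ well inside it. Let $\delta_i$ be the infimum of the separations at $z_i$ between its plaque and the other plaques of $L$, truncated at $1$. Since $L$ is embedded, $\delta_i>0$.

The ray is minimizing, so each plaque contains a bounded number of the $z_i$. The plaques in a chart are ordered, and the sum of their distances to their nearest neighbors is finite. Hence $\sum\delta_i<\infty$.

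By (8.1), for large $i$,
$$\frac{\delta_i}{\varrho(z_i)^2}\le(1+C\delta_{i+1})\frac{\delta_{i+1}}{\varrho(z_{i+1})^2}.$$
The product of the factors $1+C\delta_i$ converges. So $\delta_i\ge c\,\varrho(z_i)^2$, which is bounded below by (6.2). This contradicts $\delta_i\to0$. ∎

In particular, $\varrho$ is comparable to $\|v\|$ on $L$, and (6.3) holds on all of $L\smallsetminus Z$.

## 9. Absence of recurrence in $L\smallsetminus Z$

**Proposition 9.1.** *No component $L_+$ is recurrent.*

*Proof.* Suppose that $L_+$ is recurrent, and use the return maps $\bar R_j$ of Lemma 7.3.

*Step 1: orbit closures are compact minimal subsets of $L_+$.* Let $\Delta\subset\Sigma$ be a small open ball centered at $z\in L_+$. Let $Y$ be the closure of the set of forward returns of $z$ to $\Delta$.

Any $y\in Y$ is very close to $\bar R(z)$ for some return map $\bar R$. For large $j$, the point $\bar R_j\bar R^{-1}(y)$ is then a forward return of $y$ to $\Delta$. Since $Y$ is compact, the returns of $z$ to $\Delta$ have bounded gaps. This proves the claim.

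Fix $z$. Any $y\in L_+$ can be joined to $z$ by a path of $\gamma$-length at most $C|\log\varrho(y)|+C$. If $y'$ is on the orbit of $y$, the companion path from $y'$ ends on the orbit of $z$. By (6.3), $|\log\varrho(y')|\le C|\log\varrho(y)|+C$. Exchanging $y$ and $y'$, we conclude that
$$c\,\varrho(y)^{C}\le\varrho\le C\varrho(y)^{c}\quad\text{on the orbit of }y.\tag{9.1}$$

*Step 2: the mean return time.* Let $\Theta$ be the 1-form on $L_+$ that annihilates horizontal vectors and has $\Theta(v)=1$. Put $\beta=\mathcal L_v\Theta$. Then $\beta(v)=0$. Also, $|\beta|$ is bounded, since $\beta=d\log\varrho+O(1)$ near $Z$. For a return map, (7.1) gives
$$-u_j=\int_0^{\tau_j}(F^t)^*\beta\,dt+O(1).\tag{9.2}$$
Hence $|u_j|\le C\tau_j$.

By Lemmas 7.1 and 7.3, a subsequence of $\tau_j/\tau_j(z)$ converges, on the universal cover of $L_+$, to a positive function $\Phi$ that is constant along orbits. On transversals $\Sigma$ the convergence is in $C^2$. Since $\omega=0$, the limit equations are $Dd\Phi=\zeta\gamma$ and $d\zeta=d\Phi$. Thus, for some real constants $c_1,c_2$,
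$$Dd\Phi=(\Phi-c_1)\gamma,\qquad|d\Phi|^2=(\Phi-c_1)^2+c_2.\tag{9.3}$$
As in the proof of Lemma 7.3, $\Phi$ is either constant or has no critical points.

Apply Birkhoff's ergodic theorem in the bundle of $\gamma$-orthonormal frames over each minimal set. It shows that the time average of $(F^t)^*\beta$ exists on a dense subset of $L_+$. By (9.2), this average equals $-d\log\Phi$. So $d\log\Phi$ descends to $L_+$.

*Step 3: $c_1=c_2=0$.* Otherwise, (9.3) expresses $\Phi$ in terms of $d\log\Phi$ and its derivative. So $\Phi$ itself descends to $L_+$.

Let $\lambda_j(y)$ be the auxiliary length of the orbit segment of duration $\tau_j(y)$ from $y$. Orbits are tangent to a smooth line field on the compact manifold $L$. The first variation of length therefore gives
$$|d\log\lambda_j|\le C\sup\varrho+o(1)\quad\text{as }j\to\infty,$$
with the supremum taken over the orbit.

Follow a horizontal curve, uniformly transverse to $Z$, from a point $y_0$ on the boundary of a fixed collar to a point $y$ near $Z$. By (9.1), the integral of $\sup\varrho$ with respect to $\gamma$-length is bounded independently of $y$. So $\lambda_j(y)\ge c\lambda_j(y_0)$ for large $j$. Since $\|v\|$ is comparable to $\varrho$, we obtain
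$$\Phi(y)\ge c\,\varrho(y)^{-c}\,\Phi(y_0).$$
Thus $\Phi\to\infty$ at $Z$. It is then nonconstant and has a minimum, contrary to Step 2.

*Step 4.* We now have $|d\log\Phi|=1$ and $Dd\log\Phi=\gamma-d\log\Phi\otimes d\log\Phi\ge0$. Let $\Psi^r$ be the flow of the horizontal field that is $\gamma$-dual to $-d\log\Phi$. It is complete by (6.3), and it maps orbits to orbits. It multiplies $\Phi$ by $e^{-r}$. For $r\ge0$, convexity of $\log\Phi$ implies that it does not increase $\gamma$-lengths.

There are $r_0,t_0>0$ such that each point of $L_+$ is the center of a transversal $\gamma$-ball of radius $r_0$ whose return times are all at least $t_0$. This is clear on compact subsets of $L_+$. Near $Z$ it follows from the local form $v=-x\ell$.

Let $\Delta$ be a transversal ball at $z$ of radius less than $r_0/2$. Fix $r>0$. The map $\Psi^r$, followed by a slide of bounded duration along orbits, embeds $\Delta$ into the ball $\Delta'$ of radius $r_0$ at $\Psi^r(z)$. To see this, subdivide $[0,r]$ into short intervals; each of them gives an embedding that does not increase $\gamma$-lengths.

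By Step 1, the orbit of $z$ visits $\Delta$ at least $c\,\tau_j(z)$ times during $[0,\tau_j(z)]$, with $c$ independent of $r$. These visits correspond to distinct visits of the orbit of $\Psi^r(z)$ to $\Delta'$. The latter occur within a time interval of length
$$\tau_j(\Psi^r(z))+O(1)=(e^{-r}+o(1))\,\tau_j(z).$$
Letting $j\to\infty$ gives $c\,t_0\le e^{-r}$. For large $r$ this is false. ∎

## 10. The flow near $L$

By Proposition 9.1 and the Poincaré recurrence theorem, every invariant probability measure on $L$ is carried by $Z$. As $L$ is compact, all sufficiently long orbit segments in $L$ spend an arbitrarily large proportion of their time in any given neighborhood of $Z$.

**Lemma 10.1.** *The Weyl tensor vanishes to infinite order along $L$.*

*Proof.* Suppose that $\nabla^kW$ is the first nonzero covariant derivative of $W$ at $z\in L\smallsetminus Z$. Then $dF^t$ carries it to $\nabla^kW$ at $F^t(z)$. Apply Remark 2.3 with $w=v_z$. Here $\lambda=\varrho(F^tz)/\varrho(z)$. The factor $\mu$ is bounded above and below, since $\varrho$ is comparable to $\|v\|$. The orbit accumulates on $Z$, so $\lambda\to0$ along a sequence of times. Hence $\nabla^kW$ is unbounded on $M$, which is absurd. ∎

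Near $L$, the function $\sqrt q$ is comparable to the distance from $L$. Let $X$ be the Euler field of a tubular neighborhood of $L$. On this neighborhood, off $L$, define
$$\theta=-\frac{\xi(X)}q,\qquad\chi=\frac{g(\xi\wedge d\xi,\xi\wedge d\xi)}q=g(d\xi,d\xi)+\phi^2-\frac{g(dq,dq)}q.$$
The last equality uses $d\xi(v,\cdot)=\phi\xi-dq$. The function $\chi$ and the form $\xi/q$ are conformally invariant, and so the flow preserves them. We also have
$$|\theta|\le C\|v\|/\sqrt q.\tag{10.1}$$

**Lemma 10.2.** *There is a nonempty open set $\mathcal O$ whose forward orbits stay in the tubular neighborhood and satisfy, for large $t$,*
$$\sqrt q\le C/t,\qquad\sqrt q/\|v\|\le C/t.\tag{10.2}$$
*Each of these orbits also satisfies $\|v\|/\sqrt q\le Ct$ along a sequence of times $t\to\infty$.*

*Proof.* We have $d_v\theta=-\xi([v,X])/q$. The field $[v,X]$ vanishes on $L$. Its linearization takes values in $TL$, because the linearized flow commutes with the Euler field of the normal bundle. Since $\xi$ annihilates $TL$, the function $\xi([v,X])$ vanishes to second order along $L$. So $d_v\theta$ is bounded. Both $d_v\theta$ and $\chi$ extend continuously to the bundle of normal directions of $L$.

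Consider $p\in Z\cap L$, with $B$ as in (5.2), and the normal direction of a vector $x$. Let $\Pi$ be the linear part of $X$ at $p$, which is a projection with kernel $T_pL$. The two extensions have the values
$$d_v\theta=\frac{\langle Bx,B\Pi x-\Pi Bx\rangle}{\langle Bx,Bx\rangle},\qquad\chi=\chi_0-\frac{4\langle A^2x,A^2x\rangle}{\langle x,\ell\rangle^2+\langle Ax,Ax\rangle}.$$
The number $\chi_0$ depends only on the eigenvalues of $A$, so it is the same for all $p$.

For the two normal directions with $Ax=0$, we have $Bx\in T_pL$ and $B\Pi x-Bx\in\mathbb R\ell$. So $d_v\theta=1$ there. These directions are characterized by $\chi=\chi_0$. Therefore we can choose $\epsilon>0$ and a neighborhood $V$ of $Z\cap L$ with the following property. At points of $V$ where $\chi>\chi_0-\epsilon$, the normal direction is close to one of these two, and $d_v\theta\ge\frac12$.

Choose $T$ so large that orbit segments of duration $T$ in $L$ spend nearly all their time in $V$. The same then holds for segments starting within some distance $\delta$ of $L$. If $\chi>\chi_0-\epsilon$ on such a segment, $\theta$ increases along it by at least $T/4$.

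By (10.1), there is $\theta_0$ such that $\theta>\theta_0$ forces the distance from $L$ to be less than $\delta$. Put
$$\mathcal O=\{\theta>\theta_0,\ \chi>\chi_0-\epsilon\}.$$
This set is nonempty. Indeed, approach a point of $L\smallsetminus Z$ close to $Z$ along the normal line $\mathcal T/TL$. Then $\chi>\chi_0-\epsilon$ in the limit, and $\theta\to+\infty$ from one of the two sides.

The map $F^T$ sends $\mathcal O$ into itself. Along its orbits, $ct\le\theta\le Ct$ for large $t$. Now (10.2) follows from (10.1).

Finally, these orbits visit $V$ at arbitrarily large times. During such a visit, $|g(\ell,X)|\ge c\sqrt q$. Since $v$ is a multiple of $\ell$ on $L$, this gives $\|v\|/\sqrt q\le C(|\theta|+1)\le Ct$. ∎

*Proof of Theorem 1.1.* By Theorem 3.1, we may assume (5.1). On the set $\mathcal O$ of Lemma 10.2, the conformal factor of $F^t$ is $\lambda^2=(q\circ F^t)/q$, which tends to zero. So the flow collapses $\mathcal O$. It remains to show that $W=0$ on $\mathcal O$.

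Suppose that $W_y\ne0$ for some $y\in\mathcal O$. Since $v_y$ is spacelike, there is a null vector $w\ne0$ orthogonal to it. The vectors $w_t=dF^tw$ are null and orthogonal to $v$. Modulo $w_t$, the vector $v$ has length $\sqrt q$. So the angle between the lines of $w_t$ and $v$ is at most $C\sqrt q/\|v\|$, which is at most $C/t$ by (10.2).

The logarithmic growth rate of a vector transported by the flow is a smooth function of its direction. Both $w_t$ and $v$ are so transported. Hence
$$\big|\log\|w_t\|-\log\|v_{F^t(y)}\|\big|\le C\log t\quad\text{for large }t.$$
Consider the sequence of times in the last clause of Lemma 10.2. Along it, the factor $\mu=\|w_t\|/(\lambda\|w\|)$ lies between $t^{-C}$ and $t^C$. By Remark 2.3,
$$\|W_{F^t(y)}\|\ge c\,t^{-C}$$
along this sequence.

On the other hand, Lemma 10.1 and (10.2) give $\|W_{F^t(y)}\|=O(t^{-k})$ for every $k$. This contradiction shows that $\mathcal O$ is conformally flat. ∎

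Alternative (b) cannot be omitted, even if $v$ is locally Killing near each of its zeros. Take the Hopf manifold $(\mathbb R^{1,n-1}\smallsetminus\{0\})/(x\sim2x)$ and the linear field $\ell\wedge e$, cf. [5, Section 2.1]. All its zeros are of the form (5.2), and its flow is not relatively compact. In this example, $L$ is the image of the hyperplane $\ell^\perp$.
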